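\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{rem}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Fp{\overline{\mathbb F}_p}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\fu{\mathfrak u}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\bp{\mathbf p}
\def\ot{\otimes}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Skein modules of non-Haken homology spheres]{Skein modules of non-Haken homology spheres, roots of unity, and torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Skein theory, torsion, roots of unity, homology sphere, Azumaya algebra}

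\begin{abstract}
Przytycki conjectured that the Kauffman bracket skein module $S(M)$ of a non-Haken 3-manifold is torsion free over $\Z[A^{\pm1}]$. For every non-Haken integral homology sphere $M$ and every $N\geq 1$, we prove that $S(M)$ has no $(A^N-1)$-torsion and that $S(M)/(A^N-1)S(M)$ is projective. In particular, the dimension of the skein module is the same at all roots of unity, in all characteristics.

As an application, $S(M)$ is free whenever it is finitely generated. So, for homology spheres, Przytycki's conjecture follows from the finiteness conjecture of Detcherry, Kalfagianni and Sikora. We do not prove the latter.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our ground ring is $R=\Z[A^{\pm1}]$, and all manifolds are compact and oriented. The {\bf Kauffman bracket skein module} $S(M)$ of a 3-manifold $M$ is the $R$-module spanned by the framed links in $M$, modulo the relations
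$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-A^2-A^{-2})L.$$
For a unit $\zeta$ of a commutative ring $\Lambda$, we put $S_\zeta(M;\Lambda)=S(M)\ot_R\Lambda$, where $A$ acts on $\Lambda$ by $\zeta$.

A closed 3-manifold is {\bf non-Haken} if it is irreducible and contains no two-sided incompressible surface. It is a {\bf homology sphere} if it has the integral homology of $S^3$. The following is the closed case of a conjecture of Przytycki.

\begin{conjecture}[Problem 1.92(E) in \cite{Kirby}]\label{conjP}
If $M$ is closed and non-Haken, then $S(M)$ is torsion free.
\end{conjecture}

Hoste and Przytycki proved it for lens spaces \cite{HP1}, and Belletti and Detcherry studied it for Seifert manifolds \cite{BD}. We call an element of $S(M)$ {\bf cyclotomic torsion} if it is annihilated by a product of polynomials $A^N-1$. The torsion that essential spheres are known to produce is of this kind \cite{HP2,De1}.

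Let $M$ be non-Haken. Then $d(M)=\dim_\C S_{-1}(M;\C)$ is finite. It is the number of $SL_2(\C)$-characters of $\pi_1(M)$, counted with multiplicity \cite{Bu,PS1}. We prove the cyclotomic part of Conjecture \ref{conjP} for all homology spheres.

\begin{theorem}\label{t1}
Let $M$ be a non-Haken homology sphere, and let $N\geq1$.
\begin{enumerate}
\item Multiplication by $A^N-1$ is injective on $S(M)$.
\item $S(M)/(A^N-1)S(M)$ is a projective $R/(A^N-1)$-module of rank $d(M)$.
\end{enumerate}
In particular, $\dim_kS_\zeta(M;k)=d(M)$ for every field $k$ and every root of unity $\zeta\in k$.
\end{theorem}

The closest earlier results concern complex roots of unity of special orders. For order $2N$ with $N$ odd, Farajzadeh-Tehrani, Frohman and Kania-Bartoszynska \cite{FFK} and Kitaeff \cite{Kit} computed the summands of $S_\zeta(M;\C)$ at isolated non-central characters. For order $2p$ with $p$ a large prime, Detcherry treated the central characters of rational homology spheres and constructed free integral forms at the primes above $p$ \cite{De2}. He also described $S_{\pm i}(M;\C)$ \cite{De1}. Theorem \ref{t1} allows every order and every prime. Moreover, part (1) cannot be read off from dimensions, because a divisible torsion module vanishes under every specialization. We obtain both parts from the following flatness statement.

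\begin{theorem}\label{t2}
Let $M$ be a non-Haken homology sphere. For every maximal ideal $\fm$ of $R$, we have $\Tor_1^R(S(M),R/\fm)=0$.
\end{theorem}

The proof uses two presentations of $S(M)$, both coming from a Heegaard splitting. The first is a tensor product over the skein algebra of the Heegaard surface. Its first homology vanishes at the nontrivial characters, because we show that this algebra is Azumaya there in every characteristic. For the Azumaya locus over $\C$, see \cite{FKL,GaJS}. The second presentation is a complex made of annular Temperley--Lieb diagrams, and its first homology vanishes at the trivial character.

Detcherry, Kalfagianni and Sikora conjectured that $S(M)$ is finitely generated over $R$ for every non-Haken $M$ \cite{DKS}. For homology spheres, their conjecture now implies Przytycki's.

\begin{theorem}\label{t3}
Let $M$ be a non-Haken homology sphere.
\begin{enumerate}
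\item If $S(M)$ is finitely generated, or is a direct sum of finitely generated modules, then it is free of rank $d(M)$.
\item In any case, every $A^N-1$ acts bijectively on the torsion submodule of $S(M)$. So this submodule has no nonzero finitely generated quotient.
\end{enumerate}
\end{theorem}

These results fall short of the full Conjecture \ref{conjP}. We treat only homology spheres, and without finite generation we do not exclude the divisible torsion described in Theorem \ref{t3}(2).

\section{Preliminaries}

This section fixes notation and states the known results that we use.

\subsection{Skein modules and 2-handles}\label{handles}
For a finite set $\bp$ of framed points in the boundary of a 3-manifold $X$, let $S(X,\bp)$ be the skein module of tangles ending at $\bp$. For a surface $F$, the algebra $S(F)=S(F\times[0,1])$ is a free $R$-module with basis the multicurves \cite{Pr}. Hence the skein module of a handlebody is free. For any field $k$, the algebra $S_\zeta(F;k)$ has no zero divisors \cite{PS2}.

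Let $\gamma\subset\partial X$ be a simple closed curve, and let $\bp$ consist of two points of $\gamma$, framed along $\gamma$. Crossingless diagrams in the annulus $\gamma\times[0,1]$, inside an outer collar of $X$, define three maps:
\begin{itemize}
\item $\cap:S(X,\bp)\to S(X)$ joins the two endpoints by an arc;
\item $\cup:S(X)\to S(X,\bp)$ adds an arc joining the two points;
\item $\tau:S(X,\bp)\to S(X,\bp)$ moves both endpoints half a turn along $\gamma$.
\end{itemize}
We have $\cap\tau^2=\cap$ and $\tau^2\cup=\cup$. So we get a complex in degrees $3,2,1,0$:
\begin{equation}\label{cx}
S(X)\xrightarrow{(1-\tau)\cup}S(X,\bp)\xrightarrow{1+\tau}S(X,\bp)\xrightarrow{\cap(1-\tau)}S(X).
\end{equation}
The maps belonging to disjoint curves $\gamma_1,\dots,\gamma_g$ commute. We write $C_\bullet(X)$ for the resulting total complex, which lies in degrees $0,\dots,3g$. The image of $\cap(1-\tau)$ is spanned by the handle slide relations along $\gamma$. Thus $H_0(C_\bullet(X))$ is the skein module of $X$ with 2-handles attached along the $\gamma_j$. Attaching a 3-handle does not change a skein module \cite{Pr}.

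\subsection{Characters and the Chebyshev homomorphism}\label{cheb}
Let $X$ be a handlebody and $K$ an algebraically closed field. Sending a knot $\gamma$ to $-\tr\gamma$ identifies $S_{-1}(X;K)$ with the ring of invariant functions on $\Hom(\pi_1X,SL_2(K))$ \cite{Bu,PS1,Do1}. So its $K$-points are the characters of semisimple representations. A spin structure identifies $S_1$ with $S_{-1}$ \cite{Ba}. We only apply this to submanifolds of a fixed homology sphere, using its unique spin structure.

We call a root of unity $\zeta$ {\bf normalized} if its order is odd (the {\bf odd case}) or divisible by $8$ (the {\bf even case}). Let $\ell$ be the order of $\zeta^4$, and put $\epsilon=\zeta^{\ell^2}=\pm1$. Let $\Lambda$ be either $\Z[\zeta]\subset\C$ or $\Fp$. Define polynomials $T_m$ by $T_m(x+x^{-1})=x^m+x^{-m}$.

Let $X$ be a thickened surface. Threading each component of a framed link by $T_\ell$ defines a linear map
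$$\Phi:S_\epsilon(X;\Lambda)\to S_\zeta(X;\Lambda).$$
It is an algebra homomorphism, and $\Phi(\alpha)\beta=\zeta^{2\ell\,\alpha\cdot\beta}\beta\,\Phi(\alpha)$ for multicurves $\alpha,\beta$ with mod $2$ intersection number $\alpha\cdot\beta$ \cite{BW,Le}. These statements are proved over $\C$. They hold over $\Z[\zeta]$ by freeness, and then over $\Fp$ by reduction.

Let $\Sigma$ be a closed surface. In the odd case, put $Z=S_\epsilon(\Sigma;\Lambda)$. In the even case, let $Z$ be the degree zero part of $S_\epsilon(\Sigma;\Lambda)$ for the grading by $H_1(\Sigma;\Z/2)$. In both cases $\Phi(Z)$ is central. Let $Z_0\subset Z$ be generated by the functions $(\tr\gamma)^2$. Note that $\Phi((\tr\gamma)^2)=T_{2\ell}(\gamma)+2$.

There are curves $J_1,\dots,J_s$ such that the products $J_1^{m_1}\cdots J_s^{m_s}$ span $S(\Sigma)$ \cite{AF,FKL}. Hence $S_\zeta(\Sigma;\Lambda)$ is a finite $Z_0$-module, and $Z_0$ and $Z$ are finitely generated $\Lambda$-algebras by the Artin--Tate lemma.

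\subsection{The quantum group}\label{qg}
In this subsection and the next, $k=\Fp$, the element $\zeta\in k^\times$ is normalized, and $q=\zeta^2$. Our references are \cite{PW,Do2,DPS}. The Hopf algebra $\cO=O_q(SL_2)$ has generators $a,b,c,d$ and relations
\begin{gather*}
ba=qab,\quad ca=qac,\quad db=qbd,\quad dc=qcd,\quad bc=cb,\\
ad-q^{-1}bc=da-qbc=1.
\end{gather*}
Let $\cC$ be its category of finite dimensional comodules, and let $V$ be the standard comodule, with weights $\pm1$. We use the ribbon structure for which $V$-colored tangles satisfy the Kauffman relations with $A=\zeta$. The usual operators $E,F,K$ act on every comodule, and $K$ acts on weight $w$ by $q^w$. The braiding is the flip composed with
\begin{equation}\label{R}
\zeta^{w\ot w}\sum_{0\le j<\ell}c_j\,E^j\ot F^j,\qquad c_0=1,\quad c_1=q-q^{-1}.
\end{equation}

Let $\nabla(m)$ be the $m$-th quantum symmetric power of $V$. A comodule is {\bf good} if it has an increasing exhaustive filtration with quotients of the form $\nabla(m)$. We need the following facts.
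\begin{itemize}
\item Tensor products of good comodules are good. The higher derived functors of the invariants $W\mapsto W^{\rm inv}$ vanish on good comodules.
\item The kernel of $V^{\ot m}\to\nabla(m)$ is good, and $(V^{\ot m})^{\rm inv}$ is spanned by crossingless matchings.
\item With the adjoint coaction, the degree filtration of $\cO$ has quotients $\nabla(m)\ot\nabla(m)$.
\item The $V^{\ot m}$ generate $D^b(\cC)$ under shifts, cones and direct summands.
\end{itemize}

The elements $a^\ell,b^\ell,c^\ell,d^\ell$ generate a Hopf subalgebra isomorphic to $k[SL_2]$. Write $P=PGL_2$. Put $G=SL_2$ and $\kappa=\ell^3$ in the odd case, and put $G=P$ and $\kappa=2\ell^3$ in the even case. Thus $k[P]\subset k[G]\subset\cO$. The quotient of $\cO$ by the augmentation ideal of $k[G]$ is dual to a unimodular Hopf algebra $\fu$ of dimension $\kappa$. For $\ell>1$, it is generated by $E,F,K$, with $E^\ell=F^\ell=0$. For $\ell=1$, it is $k$. For every comodule $W$, the space $W^{\fu}$ is a $G$-module and $W^{\rm inv}=(W^\fu)^G$.

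The invariants of the translation action of $\fu$ on $\cO$ are $k[G]$. By the Kreimer--Takeuchi theorem \cite{KT}, $\cO$ is a projective right $k[G]$-module of rank $\kappa$, and left multiplications and translations give an isomorphism
\begin{equation}\label{galois}
\cO\,\#\,\fu\simeq\End_{k[G]}(\cO).
\end{equation}

The operators $E,F$ act by zero on $G$-modules. By \eqref{R}, a $G$-module has trivial double braiding with every comodule, and its braiding with a comodule whose weights are even is the flip. On $P$-modules, the ribbon structure is the usual symmetric one.

\subsection{Internal skein modules}\label{internal}
We recall a construction from \cite{BBJ,GJS}; compare the stated skein modules of \cite{CL}. Fix a disk in $\partial X$ away from $\bp$. The {\bf internal skein module} $\cS(X,\bp)$ is spanned by pairs $(\Gamma,w)$. Here $\Gamma$ is a $\cC$-colored ribbon graph with $V$-colored ends at $\bp$ and a row of ends on the disk, colored by $W_1,\dots,W_r$, and $w\in W_1\ot\cdots\ot W_r$. The relations are the local relations of $\cC$, and the rule that a coupon may be pushed through the disk and applied to $w$. This space is an $\cO$-comodule. It has the following properties.

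\begin{enumerate}
\item Sliding $\bp$ into the disk, on the left or on the right, identifies $\cS(X,\bp)$ with $V^{\ot|\bp|}\ot\cS(X)$ or with $\cS(X)\ot V^{\ot|\bp|}$.
\item Let $H$ be a handlebody of genus $g$. Coloring its $j$-th handle by $W_j$ gives a map $\bigotimes_j(W_j^*\ot W_j)\to\cS(H)$. These maps identify $\cS(H)$ with $\cO^{\ot g}$, with the adjoint coaction. We call the $2g$ tensor factors $W_j^*,W_j$ the {\bf legs}.
\item If a surface $Y\subset\partial X\setminus\bp$ meets the disk along an arc, then $\cS(Y\times[0,1])$ is an algebra. It acts on $\cS(X,\bp)$ by gluing a collar, with the new ends placed on the left. The action map is a comodule map.
\item Strands colored by $G$-modules can be passed through any other strand. Superposing graphs colored by $P$-modules makes $\cS(X,\bp)$ an equivariant module over $k[\Hom(\pi_1X,P)]$, naturally in $X$.
\end{enumerate}
The adjoint representation of $P$ has class $T_{2\ell}([V])+1$ in the Grothendieck ring of $\cC$. So adding $T_{2\ell}(\gamma)+2$ is the action of the function $(\tr\gamma)^2$ in (4).

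\begin{lemma}\label{inv}
For a handlebody $H$, the natural map $S(H,\bp)\ot_Rk\to\cS(H,\bp)^{\rm inv}$ is bijective.
\end{lemma}

\begin{proof}
Regard $H$ as a thickened disk with $g$ bands. The source is spanned by crossingless diagrams with $m_j$ strands in the $j$-th band, joined in the disk by a matching with no arc returning to the same end of a band. Call such matchings reduced.

The degree filtration of $\cO^{\ot g}\ot V^{\ot|\bp|}$ has graded pieces
$$\bigotimes_j\big(\nabla(m_j)\ot\nabla(m_j)\big)\ot V^{\ot|\bp|}.$$
Each piece is a quotient of a tensor power of $V$ by a good subcomodule. So its invariants are spanned by the images of crossingless matchings, and the non-reduced ones map to zero. The dimension of these invariants depends only on the character. Hence it is the classical dimension, which is the number of reduced matchings. Thus the leading terms of our spanning diagrams form a basis of the invariants of the associated graded comodule.
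\end{proof}

\section{Homology spheres and fourth roots of unity}

From now on, $M$ is a non-Haken homology sphere and $\pi=\pi_1(M)$. This section reduces the problem to normalized roots of unity and sets up the first presentation of $S(M)$.

\subsection{Rescaling by the writhe}
The next lemma rescales each link by a root of unity raised to its writhe. For $A^4=1$, this appears in \cite{Si} and in Proposition 5.2 of \cite{De1}. Wang used such a rescaling, with arbitrary parameter, for $SL_n$-skein algebras \cite{Wa}.

\begin{lemma}\label{twist}
There is a $\Z[i]$-linear automorphism of $S(M)\ot_\Z\Z[i]$ which is semilinear with respect to $A\mapsto iA$.
\end{lemma}

\begin{proof}
Orient a framed link $L$, and let $w(L)$ be its linking number with its push-off. Reversing a component changes $w(L)$ by a multiple of $4$. So $\theta(L)=(-1)^{|L|}i^{-w(L)}$ is independent of the orientation, where $|L|$ is the number of components.

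We claim that $\theta(L_0)=-i\theta(L_\times)$ and $\theta(L_\infty)=i\theta(L_\times)$. The oriented smoothing of a crossing of sign $s$ changes $|L|$ by one and $w$ by $-s$. It is $L_0$ if $s=1$, and $L_\infty$ if $s=-1$. This proves the claim for oriented smoothings. If the two strands lie on different components, both smoothings are oriented smoothings for suitable orientations. Otherwise, the two strands of the oriented smoothing lie on different components. After reversing one of them, the other smoothing is obtained by a coherent untwisted band move. This move preserves $w$ and changes $|L|$ by one, which proves the claim.

Also $\theta(L\sqcup\bigcirc)=-\theta(L)$. Hence $L\mapsto\theta(L)L$, $A\mapsto iA$ preserves both skein relations.
\end{proof}

Every root of unity becomes normalized after multiplication by a power of $i$.

\subsection{The Heegaard splitting}\label{heeg}
Fix a stabilized Heegaard splitting $M=H_1\cup_\Sigma H_2$ of genus $g\geq2$. Each group $\pi_1H_i$ has a free generator which is trivial in $\pi$. Multiplying it by a word in the other generators, we obtain:
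\begin{equation}\label{gen}
\text{every element of $\pi$ is the image of a free generator of $\pi_1H_i$.}
\end{equation}

Let $\gamma_1,\dots,\gamma_g\subset\Sigma$ be a complete system of meridians of $H_2$. They define complexes $C_\bullet(H_1)$ and $C_\bullet(\Sigma\times[0,1])$, the latter with the curves on the side facing $H_2$. The modules $S(H_1)$ and $S(H_2)$ are left and right $S(\Sigma)$-modules, generated by the empty link. Put
$$I=\ker\big(S(\Sigma)\to S(H_2)\big),\qquad J=\ker\big(S(H_1)\to S(M)\big).$$
By subsection \ref{handles}, there is a commutative square of surjections
\begin{equation}\label{square}
\begin{array}{ccc}
C_1(\Sigma\times[0,1])&\longrightarrow& I\ot_{S(\Sigma)}S(H_1)\\
\downarrow&&\downarrow\\
C_1(H_1)/\partial C_2(H_1)&\longrightarrow& J.
\end{array}
\end{equation}
In particular $S(M)=S(H_2)\ot_{S(\Sigma)}S(H_1)$.

Let $\Lambda$ and $\zeta$ be as in subsection \ref{cheb}. Put
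$$Q_\Lambda=\Tor_1^{S_\zeta(\Sigma;\Lambda)}\big(S_\zeta(H_2;\Lambda),S_\zeta(H_1;\Lambda)\big).$$
Since $S(H_1)$ and $S(H_2)$ are free over $R$, we have
\begin{equation}\label{tors}
\begin{split}
\Tor_1^R(S(M),\Lambda)&=\ker\big(J\ot_R\Lambda\to S_\zeta(H_1;\Lambda)\big),\\
Q_\Lambda&=\ker\big((I\ot_{S(\Sigma)}S(H_1))\ot_R\Lambda\to S_\zeta(H_1;\Lambda)\big).
\end{split}
\end{equation}
So $\Tor_1^R(S(M),\Lambda)$ is a quotient of $Q_\Lambda$. Let $\mathfrak a\subset Z$ be the sum of the annihilators of $S_\zeta(H_1;\Lambda)$ and $S_\zeta(H_2;\Lambda)$.

\begin{lemma}\label{finite}
Every point of $Z/\mathfrak a$ with values in an algebraically closed field $K$ comes from a representation $\pi\to SL_2(K)$. The $\Lambda$-modules $Z/\mathfrak a$, $S_\zeta(M;\Lambda)$ and $\Tor_1^R(S(M),\Lambda)$ are finitely generated.
\end{lemma}

\begin{proof}
The kernel of $Z\to S_\epsilon(H_i;\Lambda)$ kills the empty link, and hence kills $S_\zeta(H_i;\Lambda)$. Also $S_\epsilon(H_i;\Lambda)$ is integral over $Z$. So a point of $Z/\mathfrak a$ comes from a semisimple representation $\rho_i$ of $\pi_1H_i$, for $i=1,2$.

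In the odd case, $\rho_1$ and $\rho_2$ have the same character on $\Sigma$. In the even case, their characters differ by a homomorphism $\chi:\pi_1\Sigma\to\{\pm1\}$. As $M$ is a homology sphere, $\chi=\chi_1\chi_2$ with $\chi_i$ defined on $\pi_1H_i$. Replacing $\rho_i$ by $\chi_i\rho_i$ does not change the point of $Z$. So in both cases we may assume that $\rho_1$ and $\rho_2$ are conjugate on $\pi_1\Sigma$. They then define a representation of $\pi$.

All traces of such a representation are integral over $\Z$. Otherwise some trace has a pole at a discrete valuation of the field generated by the matrix entries. Then $\pi$ acts on a tree without a fixed point, which is impossible for a non-Haken manifold \cite{CS}. Thus the quotient of the finitely generated algebra $Z/\mathfrak a$ by any prime ideal is integral over $\Lambda$, and so $Z/\mathfrak a$ is finite over $\Lambda$. Finally, $S_\zeta(M;\Lambda)$ and $Q_\Lambda$ are finite $Z/\mathfrak a$-modules.
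\end{proof}

\section{The nontrivial characters}\label{nontriv}

In this section and the next, $k=\Fp$ and $\zeta\in k^\times$ is normalized. We omit $k$ from the notation for skein modules. For a representation $\rho$ in $SL_2(k)$, let $\bar\rho$ be the induced representation in $P$. If $\rho$ is defined on $\pi_1\Sigma$, it determines a maximal ideal $\fn_\rho\subset Z_0$. We write $\fn$ for the ideal of the trivial representation. Our goal is to show that $Q_k$ is supported at $\fn$.

\begin{lemma}\label{perfect}
Let $\rho$ be a representation of a finitely generated group in $SL_2(k)$, with nontrivial perfect image.
\begin{enumerate}
\item The image contains an element with eigenvalues $\lambda^{\pm1}$, where $\lambda^4\neq1$.
\item $\rho$ is irreducible, and the scheme-theoretic stabilizer of $\bar\rho$ in $P$ is trivial.
\item If $(\tr\rho')^2=(\tr\rho)^2$, then $\bar\rho'$ is conjugate to $\bar\rho$.
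\end{enumerate}
\end{lemma}

\begin{proof}
The image is finite and not solvable. By Burnside's theorem, its order has a prime factor other than $2$ and $p$. This gives (1). Non-solvability also gives irreducibility. Let $h$ be an invertible matrix over a commutative $k$-algebra with $h\rho h^{-1}=\chi\rho$ for a scalar function $\chi$. Then $\chi$ is a character of the perfect image, so $\chi=1$ and $h$ is scalar. This proves (2).

If $p=2$, the hypothesis of (3) gives $\tr\rho'=\tr\rho$, so $\rho'$ is conjugate to $\rho$. If $p$ is odd, the adjoint representation of $\rho$ is irreducible, since it is self-dual and the stabilizer of a line is solvable. Its characteristic polynomials are determined by $(\tr\rho)^2$. So it is isomorphic to the adjoint representation of $\rho'$. A scalar multiple of the isomorphism lies in $SO_3=P$.
\end{proof}

Suppose that $\bar\rho\in P^r$ is as in (2). Then $\bar\rho$ is a stable point with trivial stabilizer, so $P^r\to P^r/\!/P$ is a principal bundle over a neighborhood of its image \cite{MFK}. By descent, for every equivariant $k[P^r]$-module $W$,
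\begin{equation}\label{descent}
W^P\to W/\fm_{\bar\rho}W\ \text{ is surjective.}
\end{equation}
If $W$ is finitely generated and locally free at $\bar\rho$, then $W^P$ is locally free at the image of $\bar\rho$.

\subsection{Simple modules from handlebodies}
Let $H$ be $H_1$ or $H_2$. We write the argument for left modules; for $H_2$ one reverses the orientation. Let $\Sigma^*$ be the complement in $\Sigma$ of the disk used to define $\cS(H)$, and put $D=\cS(\Sigma^*\times[0,1])$. The next lemma is a form of Alekseev's description of $D$ by Heisenberg doubles \cite{Al}.

\begin{lemma}\label{ops}
The image of $D$ in $\End(\cS(H))$ is the algebra of all endomorphisms of the right $k[G^g]$-module $\cO^{\ot g}$. The algebra $k[P^g]$ acts on $\cS(H)$ by right multiplication.
\end{lemma}

\begin{proof}
This is clear for $\ell=1$, so let $\ell>1$. Consider a $V$-colored arc in the collar which encircles the first $r$ legs. With vectors at its two ends, it acts by a matrix entry of the double braiding of $V$ with these legs. By \eqref{R}, the four entries lie in $\fu$. Up to nonzero scalars, three of them are $K^{\pm1}$ and the products of $E$ and of $F$ with powers of $K$. So they generate $\fu$. Hence the image of $D$ contains the diagonal action of $\fu$ on the first $r$ legs, for every $r$. By the identity
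$$1\ot h=\sum(S(h_{(1)})\ot1)\,\Delta(h_{(2)}),$$
it contains the action of $\fu$ on each single leg.

Now run a $V$-colored arc along the $j$-th handle. If its ends are inserted between the legs $W_j^*$ and $W_j$, it acts on the $j$-th factor by left multiplication by $a,b,c$ or $d$. To get elements of $D$, we move both ends to the left, over the first $2j-1$ legs. This composes the four multiplications with an invertible $4\times4$ matrix of operators, namely the braiding of $V^*\ot V$ with these legs. The weights of $V^*\ot V$ are even. So by \eqref{R}, this matrix and its inverse have entries in $\fu$. Hence the image of $D$ contains all left multiplications. By \eqref{galois}, it contains all right $k[G^g]$-linear maps.

The weights of $D$ are even. So superposing cores of the handles colored by $G$-modules commutes with $D$. In particular it commutes with left multiplications. Evaluating on the empty graph, we see that it is right multiplication by $k[G^g]$. This proves the opposite inclusion and the last statement.
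\end{proof}

For $x\in G$, let $\cO_x=\cO/\cO\fm_x$, with the adjoint action of $\fu$.

\begin{lemma}\label{proj}
Suppose that $\ell>1$ and that $x$ is the image of $\mathrm{diag}(\lambda,\lambda^{-1})$, with $\lambda^4\neq1$. Then $\cO_x$ is a direct sum of $\kappa/\ell^2$ copies of the projective module $\fu\ot_{k[K]}k$.
\end{lemma}

\begin{proof}
Put $Y=k[a]/(a^\ell-\lambda)$ in the odd case, and $Y=k[a]/(a^{2\ell}-\lambda^2)$ in the even case. In $\cO_x$ we have $b^\ell=c^\ell=0$ and $d=a^{-1}(1+q^{-1}bc)$. Counting dimensions,
$$\cO_x=\bigoplus_{0\le s,t<\ell}Yb^sc^t.$$

Up to factors $K^{\pm1}$, the adjoint action of $E$ is the difference of its two translation actions. These are skew derivations. One sends $b\mapsto a$, $d\mapsto c$, the other sends $b\mapsto d$, $a\mapsto c$, and each kills the remaining generators. So, modulo terms of higher degree in $b,c$,
$$E\cdot a^rb^sc^t\equiv\frac{q^s-q^{-s}}{q-q^{-1}}\,\big(q^\alpha a^{r+1}-q^\beta a^{r-1}\big)b^{s-1}c^t,$$
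where $\alpha,\beta$ are affine functions of $r,s,t$ with integer coefficients. The fraction is nonzero for $0<s<\ell$.

Fix $s,t$. Define operators on $Y$ by $U(a^r)=q^\alpha a^{r+1}$ and $U'(a^r)=q^\beta a^{r-1}$. The sum of an integral affine function over $r,r+2,\dots,r+2\ell-2$ is divisible by $\ell$, and $q^\ell=\pm1$. Hence $(U'^{-1}U)^\ell$ is diagonal with entries $\pm\lambda^2\neq1$. So $U-U'$ is invertible. The same argument applies to $F$, with $b$ and $c$ exchanged.

It follows that $E^sF^t$ maps $Y(bc)^{\ell-1}$ onto $Yb^{\ell-1-s}c^{\ell-1-t}$, modulo terms of higher degree. Since $K$ fixes $Y(bc)^{\ell-1}$, we get a surjection $\fu\ot_{k[K]}Y(bc)^{\ell-1}\to\cO_x$. Both sides have dimension $\kappa$, so it is an isomorphism. The induced module is projective because $k[K]$ is semisimple.
\end{proof}

Put $n=\kappa^g/\ell^3$. Thus $n=\ell^{3g-3}$ in the odd case, and $n=2^g\ell^{3g-3}$ in the even case.

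\begin{proposition}\label{simple}
Let $\rho:\pi\to SL_2(k)$ be nontrivial.
\begin{enumerate}
\item The $S_\zeta(\Sigma)$-module $S_\zeta(H)$ has a simple quotient of dimension $n$ which is killed by $\fn_\rho$.
\item The localization of $S_\zeta(H)$ at $\fn_\rho$ is a Cohen--Macaulay module of dimension $3g-3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_g\in G$ be the holonomies of $\rho$ along the handles of $H$. Every free basis of $\pi_1H$ comes from a handle decomposition. So by \eqref{gen} and Lemma \ref{perfect}(1), after conjugating $\rho$ we may assume that $x_1$ is the image of $\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda^4\ne1$. By Lemma \ref{proj}, the fiber
$$B=\cO_{x_1}\ot B',\qquad B'=\cO_{x_2}\ot\cdots\ot\cO_{x_g},$$
of $\cS(H)$ is a projective $\fu$-module. Put $W=B^\fu$.

We first check that $\dim W=n$. This is clear for $\ell=1$. For $\ell>1$, the module $B$ is a sum of $\kappa/\ell^2$ copies of $\fu\ot_{k[K]}B'$. Since $\fu$ is unimodular, the invariants of each copy have dimension $\dim(B')^K$. The eigenspaces of $K$ on $\cO$ are projective $k[G]$-modules, so we can compute this dimension at $x_2=\dots=x_g=1$. There the monomial basis shows that the eigenvalues of $K$ are equidistributed among the $\ell$-th roots of unity. Hence $\dim W=(\kappa/\ell^2)(\kappa^{g-1}/\ell)=n$.

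(1) By Lemma \ref{ops}, we have surjective $\fu$-module maps $D\to\End_k(B)$ and $\cS(H)\to B$. They split, because their targets are projective. So $D^\fu\to\End_\fu(B)$ and $\cS(H)^\fu\to W$ are surjective. The module $B$ is also injective, so $\End_\fu(B)\to\End_k(W)$ is surjective.

Now $D^\fu$ and $\cS(H)^\fu$ are $P$-equivariant modules over $k[P^{2g}]$ and $k[P^g]$. Their maps to $\End_k(W)$ and $W$ factor through their fibers at $\bar\rho$. By \eqref{descent} and Lemma \ref{inv}, the maps $S_\zeta(\Sigma^*)\to\End_k(W)$ and $S_\zeta(H)\to W$ are surjective. The action of $S_\zeta(\Sigma^*)$ on $S_\zeta(H)$ factors through $S_\zeta(\Sigma)$. Finally, $Z_0$ acts through $k[P^g]^P$, so $\fn_\rho$ kills $W$.

(2) The module $\cS(H)$ is projective over $k[P^g]$. Its fiber at $\bar\rho$ has a filtration whose quotients are fibers at lifts of $\bar\rho$ to $G^g$. These are projective $\fu$-modules, by Lemma \ref{proj}. So near $\bar\rho$, the module $\cS(H)$ is projective over $k[P^g]\ot\fu$, and $\cS(H)^\fu$ is locally free. By descent, $S_\zeta(H)$ is locally free over $k[P^g]^P$ at the image of $\bar\rho$, which is a smooth point of dimension $3g-3$. By Lemma \ref{perfect}(3), it is the only point above $\fn_\rho$. Since $S_\zeta(H)$ is finite over $Z_0$, its depth and dimension are the same over both rings.
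\end{proof}

\subsection{The Azumaya property}

\begin{proposition}\label{azu}
Let $\rho:\pi\to SL_2(k)$ be nontrivial, and let $\widehat Z$ be the completion of $Z$ at the point defined by $\rho$. Then $\widehat Z$ is regular of dimension $6g-6$, and $S_\zeta(\Sigma)\ot_Z\widehat Z$ is the algebra of $n\times n$ matrices over $\widehat Z$.
\end{proposition}

\begin{proof}
{\bf Step 1}: regularity. Let $\partial\in\pi_1\Sigma^*$ be the boundary loop. The ring $S_\epsilon(\Sigma)$ is the quotient of $k[SL_2^{2g}]^P$ by the ideal generated by all $\tr(w\partial)-\tr(w)$. Near $\rho$, the images of the words $w$ span the matrix algebra. So the pullback of this ideal defines the scheme $\{\partial=1\}$. The differential of $\partial:SL_2^{2g}\to SL_2$ at $\rho$ has as cokernel the coinvariants of $\mathfrak{sl}_2$. These are dual to the invariants of $\mathfrak{pgl}_2$, which vanish by Lemma \ref{perfect}(2). By descent, $S_\epsilon(\Sigma)$ is regular of dimension $6g-6$ at $\rho$. In the even case, $p$ is odd and $Z$ is the ring of invariants of the group of sign characters. By Lemma \ref{perfect}(2), the character of $\rho$ has trivial stabilizer in this group. So $\widehat Z$ is regular of dimension $6g-6$ in both cases.

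{\bf Step 2}: the rank. Filter the skein algebras by the length of multicurves in a hyperbolic metric. The number $\nu(t)$ of multicurves of length at most $t$ is asymptotic to a positive multiple of $t^{6g-6}$ \cite{Mi}. The longest term of $\Phi(\alpha)$ consists of $\ell$ parallel copies of $\alpha$. So $\Phi$ is injective and multiplies lengths by $\ell$. In particular, the domain $S_\zeta(\Sigma)$ is torsion free over $Z$.

Suppose that $r$ elements of length at most $t_0$ are independent under left multiplication by $\Phi(S_\epsilon(\Sigma))$. Then $r\nu(t)\leq\nu(\ell t+t_0)$ for all $t$, so $r\leq\ell^{6g-6}$. In the even case, each of the $2^{2g}$ graded pieces of the domain $S_\epsilon(\Sigma)$ has rank at most one over $Z$. So in both cases $S_\zeta(\Sigma)$ has rank at most $n^2$ over $Z$.

{\bf Step 3}: matrix units. Take the simple module of Proposition \ref{simple} for $H_1$. Its central character comes from a representation $\rho'$ of $\pi_1H_1$ with $(\tr\rho')^2=(\tr\rho)^2$. By Lemma \ref{perfect}(3), $\rho'$ is conjugate to $\chi\rho$ for a sign character $\chi$. In the even case, $\rho'$ and $\rho$ define the same point of $Z$. In the odd case, we twist the module by the automorphism $L\mapsto\chi(L)L$ of $S_\zeta(\Sigma)$. Either way, $\widehat S=S_\zeta(\Sigma)\ot_Z\widehat Z$ has a simple module of dimension $n$.

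Lifting idempotents, we find pairwise isomorphic, orthogonal, nonzero idempotents $e_1,\dots,e_n\in\widehat S$. The $e_i\widehat Se_j$ are $n^2$ nonzero direct summands of a torsion free $\widehat Z$-module of rank at most $n^2$. Hence $\sum e_i=1$, and $e_1\widehat Se_1$ has rank one. This ring is finite over the normal domain $\widehat Z$, so it equals $\widehat Z$.
\end{proof}

We will use the acyclicity lemma \cite{PeSz} in the following form. Let $0\to X_m\to\dots\to X_0$ be a complex of finitely generated modules of depth at least $m$ over a Noetherian local ring. If its homology has finite length, then it is exact in positive degrees.

\begin{theorem}\label{Q}
The module $Q_k$ is annihilated by a power of $\fn$.
\end{theorem}

\begin{proof}
By Lemma \ref{finite}, $Q_k$ has finite length, and its support consists of points defined by representations $\rho$ of $\pi$. Let $\rho$ be nontrivial. By Proposition \ref{azu} and Morita equivalence, the completion of $Q_k$ at $\rho$ is $\Tor_1^{\widehat Z}(N_2,N_1)$. Here $N_i$ is a direct summand of $S_\zeta(H_i)\ot_Z\widehat Z$.

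By Proposition \ref{simple}(2), each $N_i$ is zero or has depth $3g-3$. As $\widehat Z$ is regular of dimension $6g-6$, the module $N_2$ has a free resolution of length $3g-3$. Its tensor product with $N_1$ has homology of finite length. The acyclicity lemma gives $\Tor_1^{\widehat Z}(N_2,N_1)=0$.
\end{proof}

\section{The trivial character}

The argument of Section \ref{nontriv} does not apply at the trivial character. There we use the complex $C_\bullet(H_1)$. We begin with a single 2-handle. The next lemma is a diagrammatic form of the resolution of the counit due to Collins, H\"artel and Thom \cite{CHT} and Bichon \cite{Bi}. For Temperley--Lieb categories, see also \cite{PSV}.

\begin{lemma}\label{annulus}
Let $Y$ be an annulus with $m$ marked points on its outer boundary, and let $\gamma$ be its inner boundary. Form the complex \eqref{cx} for $Y\times[0,1]$, with these $m$ additional endpoints. It is exact in positive degrees, and its homology in degree zero is free on the crossingless matchings of $m$ points in a disk.
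\end{lemma}

\begin{proof}
Write the complex as $C_0\to C_1\to C_1\to C_0$. Both modules have bases of crossingless diagrams without contractible circles. We have $C_1=C'\oplus C''$. Here $C'$ is spanned by the diagrams joining the two inner points to each other, and $C''$ by the remaining ones.

We have $C'=\cup C_0\oplus\tau{\cup}C_0$, and $\tau$ exchanges the two summands. Consider the subcomplex $C_0\to C'\to C'\to C_0$. It is exact in degrees $3$ and $2$, and it is quasi-isomorphic to the map $\cap(1-\tau)\cup:C_0\to C_0$. This map is $-A^2-A^{-2}-z$, where $z$ adds a circle around the hole. It is injective. Its cokernel is free on the pairs consisting of a matching and the complementary region which contains the hole.

The quotient complex is $1+\tau:C''\to C''$. The infinite cyclic group generated by $\tau$ permutes the basis of $C''$ freely. The orbits correspond to pairs consisting of a matching and one of its arcs. So this map is injective, and its cokernel is free on those pairs.

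Up to sign, the connecting homomorphism sends an arc to the difference of the two adjacent regions. For each matching, the regions and the arcs are the vertices and the edges of a tree. So the connecting homomorphism is injective, and its cokernel has one basis element for each matching.
\end{proof}

Let $K_\bullet$ be the complex defined in the same way as $C_\bullet(H_1)$, using the internal skein modules $\cS(H_1,\bp)$. By Lemma \ref{ops}, it is a complex of finitely generated projective $k[P^g]$-modules. Its terms are good comodules, and $K_\bullet^{\rm inv}=C_\bullet(H_1)\ot_Rk$ by Lemma \ref{inv}.

\begin{lemma}\label{support}
The homology of $K_\bullet$ is supported on $\Hom(\pi,P)\subset P^g$.
\end{lemma}

\begin{proof}
Fix $j$. Join $\gamma_j$ to the marked disk by an arc avoiding the other curves, and let $Y$ be an annular neighborhood of the union of $\gamma_j$ and this arc. Put $B=\cS(Y\times[0,1])$. Let $B_\bullet$ be the internal version of \eqref{cx} for $Y\times[0,1]$. Its terms are the free right $B$-modules $B$ and $V^{\ot2}\ot B$. Attaching a 2-handle along $\gamma_j$ gives an augmentation $B_\bullet\to k$.

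The augmented complex consists of good comodules. By Lemmas \ref{inv} and \ref{annulus}, it becomes exact after applying $\Hom(V^{\ot m},-)$, for every $m$. So it is killed by all the functors $R\Hom(V^{\ot m},-)$. The $V^{\ot m}$ generate $D^b(\cC)$, and every nonzero comodule contains a simple one. Therefore $B_\bullet$ is a free resolution of $k$.

Let $f\in k[P]$ vanish at the identity. It is central in $B$ and acts by zero on $k$. So multiplication by $f$ is null-homotopic on $B_\bullet$, by a $B$-linear homotopy. Now $K_\bullet=B_\bullet\ot_BK'_\bullet$, where $K'_\bullet$ is the complex formed with the other $g-1$ curves. Hence the function $\bar\rho\mapsto f(\bar\rho(\gamma_j))$ kills the homology of $K_\bullet$. As $f$ and $j$ vary, these functions define $\Hom(\pi,P)$.
\end{proof}

\begin{theorem}\label{triv}
There is $s\in Z_0\setminus\fn$ such that $(C_\bullet(H_1)\ot_Rk)[s^{-1}]$ is exact in positive degrees.
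\end{theorem}

\begin{proof}
Every representation of $\pi$ in $P(k)$ lifts to $SL_2(k)$, because $H^2(M;\Z/2)=0$. By Proposition \ref{simple}, or by the integrality of traces, the representations of $\pi$ define only finitely many ideals $\fn_\rho$: indeed every trace function is constant on each irreducible component of $\Hom(\pi,SL_2(k))$, as in the proof of Lemma \ref{finite}. By Lemma \ref{perfect}(1), $\fn_\rho\neq\fn$ when $\rho$ is nontrivial. Choose $s\notin\fn$ lying in all these $\fn_\rho$.

By Lemma \ref{support}, the homology of $K_\bullet[s^{-1}]$ is supported at a single point of $P^g$. The complex consists of projective modules and has length $3g=\dim P^g$. By the acyclicity lemma, it is exact in positive degrees.

Since $s$ is invariant, each term of $K_\bullet[s^{-1}]$ is a filtered colimit of good comodules. So the higher derived functors of the invariants vanish on each term. By descending induction on the degree, they vanish on the image of each differential. Taking invariants therefore preserves exactness in positive degrees.
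\end{proof}

\section{Applications: torsion and freeness}

We now combine the two presentations.

\begin{proof}[Proof of Theorem \ref{t2}]
The field $R/\fm$ is finite. Embed it in $k=\Fp$, and let $\zeta$ be the image of $A$. It suffices to show that $\Tor_1^R(S(M),k)=0$. By Lemma \ref{twist}, we may assume that $\zeta$ is normalized.

Tensor the square \eqref{square} with $k$. The algebra $Z_0$ acts on its upper left corner by stacking on the side of $H_1$. The two maps leaving this corner are $Z_0$-linear. For the horizontal map, this holds because $\Phi(Z_0)$ is central. For the vertical map, it follows from subsection \ref{internal}(4).

By \eqref{tors}, an element of $\Tor_1^R(S(M),k)$ is an element $x\in J\ot_Rk$ which vanishes in $S_\zeta(H_1;k)$. Lift $x$ to an element $t$ of the upper left corner. The images of $t$ in the two adjacent corners lie in $Q_k$ and in $H_1(C_\bullet(H_1)\ot_Rk)$. By Theorems \ref{Q} and \ref{triv}, they are killed by $\fn^m$ and by $s^m$ respectively, for some $m$.

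Write $1=\alpha+\beta s^m$, with $\alpha\in\fn^m$ and $\beta\in Z_0$. Then $\alpha t$ vanishes in one adjacent corner, and $\beta s^mt$ vanishes in the other. So both map to zero in $J\ot_Rk$. Hence $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Write $S=S(M)$. Let $\varphi$ be a cyclotomic polynomial, and put $\Lambda=R/(\varphi)=\Z[\zeta]$. Then $\Tor_1^R(S,\Lambda)$ is the kernel $S[\varphi]$ of multiplication by $\varphi$.

The groups $S/\varphi S$ and $S[\varphi]$ are finitely generated. For normalized $\zeta$, this is Lemma \ref{finite}. The general case follows from Lemma \ref{twist}, after the finite faithfully flat extension to $\Z[i,\zeta]$.

Since $\Lambda$ is a Dedekind domain, for each residue field $k$ of a maximal ideal of $\Lambda$ we have
$$\Tor_1^R(S,k)\simeq\big(S[\varphi]\ot_\Lambda k\big)\oplus\Tor_1^\Lambda(S/\varphi S,k).$$
By Theorem \ref{t2}, both summands vanish. So $S[\varphi]=0$ by Nakayama's lemma, and $S/\varphi S$ is projective over $\Lambda$. This proves (1).

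For every prime $p$, the $m$-th and the $mp$-th cyclotomic polynomials have a common root in $\Fp$. So the rank of $S/\varphi S$ is the same for both. Hence it is independent of $\varphi$, and it equals $d(M)$ for $\varphi=A+1$.

Finally, put $f=A^N-1$. The module $S/fS$ is finitely generated, since it is filtered by modules $S/\varphi S$. By (1), $\Tor_1^{R/(f)}(S/fS,k)=\Tor_1^R(S,k)=0$ for every residue field $k$ of a maximal ideal of $R/(f)$. So $S/fS$ is projective, and its rank is $d(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
(1) By Theorem \ref{t2}, every finitely generated direct summand of $S(M)$ is projective. By Theorem \ref{t1}, the ranks of the summands in a direct sum decomposition add up to $d(M)$. So $S(M)$ is finitely generated and projective of rank $d(M)$. Such modules over $\Z[A^{\pm1}]$ are free \cite{Sw}.

(2) Let $T$ be the torsion submodule of $S=S(M)$, and let $\varphi$ be a cyclotomic polynomial. By Theorem \ref{t1}(1), $\varphi$ is injective on $T$. So each element of $T$ is killed by a polynomial which is not divisible by $\varphi$, and $T/\varphi T$ is a torsion module over $R/(\varphi)$. Since $S/T$ is torsion free, $T/\varphi T$ embeds in the projective module $S/\varphi S$. Hence $T=\varphi T$.

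A nonzero finitely generated $R$-module maps onto a finite field, which is killed by some $A^N-1$. So it cannot be a quotient of $T$.
\end{proof}

\begin{rem}
To complete the proof of Conjecture \ref{conjP} for a homology sphere $M$, it now suffices to show that the torsion submodule of $S(M)$ is finitely generated. For other non-Haken manifolds, one must also treat the nontrivial reducible characters and the dihedral ones, where Lemma \ref{perfect} fails.
\end{rem}

\end{document}
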